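\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cont}{\operatorname{cont}}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\hit}{\operatorname{hit}}

\title{A polynomial algorithm for convex feasibility in floating point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give an algorithm that finds a point in a convex set $K\subseteq\R^n$, presented by an arbitrary separation oracle, in time polynomial in $n$, $\log(1/\eps)$ and $\log R$. It is assumed that $K$ contains a box of relative width $\eps$ whose side lengths lie anywhere between $2^{-R}$ and $2^R$. The ellipsoid method needs time polynomial in $R$. The main step is a polynomial cutting plane method for tropical convexity, in which each query rules out a single coordinate. As a consequence, minimum cost concave generalized flows can be found, up to a relative error $\eps$ in the gains, with a doubly logarithmic dependence on the magnitudes of the data.
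\end{abstract}

\section{Introduction}

Convex feasibility with a separation oracle is the common setting of much of polynomial time optimization. The algorithm proposes a point, and the oracle either accepts it or returns a hyperplane separating it from the feasible set $K$. If $K$ contains a ball of radius $2^{-R}$ within distance $2^R$ of the origin, then the ellipsoid method finds a feasible point in time polynomial in $n$ and $R$ \cite{Kha,GLS}. This covers linear programs with exponentially many constraints as well as nonlinear problems.

For explicitly given linear programs, the dependence on the numerical data has been removed in stages. Tardos \cite{Tar} removed the dependence on the objective and the right hand side. V\'egh \cite{Veg} gave a strongly polynomial algorithm for generalized flow maximization, where the matrix has arbitrary entries but at most two nonzeros per column. He proposed two next steps: minimum cost generalized flows, and flows with concave gain functions. The first was settled by Dadush, Koh, Natura, Olver and V\'egh \cite{DKNOV}. In 2026, OpenAI \cite{OAI} obtained a strongly polynomial algorithm for all explicit linear programs; see also \cite{LTF}.

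The second direction leads to sets that are accessible only through an oracle, and there some dependence on the numbers is unavoidable. However, the parameter $R$ of the ellipsoid method mixes two quantities: the number of significant digits needed in a solution, and the orders of magnitude of its coordinates. Consider the system $x_1\ge2$, $x_{i+1}\ge x_i^2$. Every solution has $x_n\ge 2^{2^{n-1}}$. Yet $x_i=2^{3^i}$ remains a solution if each coordinate is changed by up to one half of its value. Such a solution has a short floating point encoding. Can it always be found in time polynomial in the length of that encoding?

\medskip

We show that it can. The running time of our algorithm is polynomial in $n$, in the number $\log(1/\eps)$ of mantissa bits, and in the number $\log R$ of exponent bits (Theorem~\ref{thm:main}). Nothing is assumed about the cuts that the oracle chooses. The solution may also be required to satisfy a system of linear equations exactly.

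The difficulty is to locate the exponents. We reduce this to the following game. An integer vector $z$ is hidden. In response to a query $y$, an adversary names one coordinate that does \emph{not} maximize $z_i-y_i$. We call this \emph{one-sided search}, and solve it in polynomial time (Theorem~\ref{thm:search}).

\medskip

The closest earlier result is the \emph{price search} of \cite{OAI}, which we cite as it is presented in \cite{LTF,MPG,LXF}; see also \cite{Fea}. In price search, a query is answered with a sign for \emph{every} coordinate. The output satisfies every hidden system of lower and upper bounds that is consistent with the signs. For an explicit linear program, primal solutions provide the lower bounds and dual solutions the upper bounds. A separation oracle, in contrast, may keep returning constraints on a few coordinates and say nothing about the others. There may then be no consistent system of upper bounds, and the lower bounds alone are satisfied by raising all prices. Hence the guarantee of price search does not apply. The work on $\ell_\infty$-contractions \cite{CLY,SF} also assumes an answer in every coordinate.

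We adopt the architecture of \cite{OAI} and claim no novelty for it. It consists of a recursion of logarithmic depth and constant branching, weights on bounded tuples of guessed coordinates, prices chosen by a market, weight lent to the recursive calls, and pivots that raise a threshold. What is new is the replacement of the upper bounds. We use stakes computed from the adversary's own answers, a Hausdorff-type content on the recursion tree that tells which answers can be trusted, and an entropy argument showing that enough of them can. The proofs do not use any result of \cite{OAI}.

\medskip

Section~\ref{sec:prelim} states the results and gives an overview. Section~\ref{sec:alg} describes the search algorithm. Its correctness is proved in Section~\ref{sec:analysis}, and its running time is bounded in Section~\ref{sec:time}. Section~\ref{sec:transform} derives the results on convex sets and on flows; it can be read directly after Section~\ref{sec:prelim}. Section~\ref{sec:final} discusses limitations and open questions.

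\section{Preliminaries}\label{sec:prelim}

Let $[n]=\{1,\ldots,n\}$ and $x^+=\max\{x,0\}$. For a statement $P$, let $[P]$ be $1$ if $P$ holds and $0$ otherwise. For $s\in\R^n$ and $A\subseteq[n]$, we write $s(A)=\sum_{i\in A}s_i$, and $1_A$ denotes the indicator vector of $A$.

\subsection{Convex feasibility}

A \emph{separation oracle} for a convex set $K\subseteq\R^n$ receives a point $\hat x$. If $\hat x\in K$, it says so. Otherwise it returns a \emph{cut}, that is, a nonzero vector $(a_0,\ldots,a_n)$ such that $a_0+\sum_i a_ix_i$ is nonpositive on $K$ and nonnegative at $\hat x$. For $0<\eps\le1$ and an integer $R\ge2$, an \emph{$(\eps,R)$-box} with center $c$ is a set
\[
\prod_{i=1}^n[c_i-\rho_i,\,c_i+\rho_i],\qquad\text{where}\quad \rho_i\ge\eps|c_i|,\quad 2^{-R}\le\rho_i\le2^R\quad\forall i\in[n].
\]

\begin{theorem}\label{thm:main}
Assume we are given $\eps$, $R$, a system $Ax=b$ of at most $n$ equations, and a separation oracle for a convex set $K\subseteq\R^n$. Call an $(\eps,R)$-box \emph{admissible} if it is contained in $K$ and its center satisfies $Ac=b$. There is a deterministic algorithm for the following tasks that uses $\operatorname{poly}(n,\log(1/\eps),\log R)$ arithmetic operations, comparisons and oracle calls.
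\begin{enumerate}[(i)]
\item Find $x\in K$ with $Ax=b$, or conclude that there is no admissible box.
\item Given also values and subgradients of a convex function $g$ on $K$, find such an $x$ with $g(x)\le\sup_Bg$ for every admissible box $B$, or conclude that there is none.
\end{enumerate}
\end{theorem}

The operations are $+,-,\times,/$. If the input and the cuts are rational, then all numbers have encoding size polynomial in $n$, $R$, $\log(1/\eps)$ and the size of these data. Assume next that there are no equations, and that the oracle reads and writes floating point numbers, that is, numbers $\xi2^k$ with $\xi$ rational and $k$ in binary. Then the algorithm for (i) runs on a Turing machine in time polynomial in $n$, $\log(1/\eps)$, $\log R$ and the length of the cuts.

Both logarithms are needed. The real line contains $\Omega(R/\eps)$ disjoint $(\eps,R)$-boxes, and an oracle call may only reveal on which side of the query the box lies.

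\subsection{One-sided search}

In one-sided search, the algorithm submits \emph{queries} $y\in\Z^n$ and receives \emph{answers} $i\in[n]$. A vector $z$ is \emph{consistent} with the answer $i$ to $y$ if
\begin{equation}\label{eq:consistent}
z_i-y_i<\max_{j\in[n]}(z_j-y_j).
\end{equation}

\begin{theorem}\label{thm:search}
There is a deterministic algorithm that, given integers $n,U\ge2$, runs in time $\operatorname{poly}(n,\log U)$ and has the following property. Whatever the answers are, no $z\in\{0,\ldots,U\}^n$ is consistent with all of them.
\end{theorem}

\subsection{Overview of the algorithm}

We argue by contradiction and fix a consistent $z$. The algorithm keeps weights on \emph{accounts}, each of which guesses a constant number of entries of $z$. The total weight never increases. We show that the weights of the correct accounts nevertheless grow by a constant factor, in geometric mean, during every traversal of a recursion tree. This can happen only $O(\log(nU))$ times.

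Each non-root node of the tree has a vector $p$, called its probe. A leaf queries the coordinatewise median of the probes above it. For a threshold $t$, say that $p$ \emph{violates} coordinate $i$ if $z_i-p_i>t$. If most probes on a path violate few coordinates, in a suitably reweighted sense, then their median $y$ violates none. In that case, an answer $i$ certifies $z_i-y_i<t$.

A probe is chosen so that accounts guessing a violation have little weight. These accounts receive a bonus. Therefore, a probe that really violates many coordinates makes the correct accounts grow. In addition, the probe is pushed down on coordinates that were answered earlier. If these are answered again with $y_i\le p_i$, then some accounts are refuted and their weight is given to the others.

The danger is that an answer comes from a leaf where the median does violate a coordinate. Such leaves are few, but the adversary could place all answers for a given coordinate among them. We therefore trust a coordinate only if its answers are spread over the subtree. Since there are only $n$ coordinates, the adversary can prevent this on only a small fraction of the levels.

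\subsection{Parameters}

No attempt is made to optimize the following absolute constants. Let
\[
\Lambda=2^{24},\quad\kappa=2^{-33},\quad\beta=2^{-35},\quad\alpha=2^{36},\quad\theta=2^{-71},\quad\eta=2^{-42},\quad\delta=2^{-67}.
\]
They satisfy
\[
\Lambda\kappa=\tfrac1{512},\qquad\beta=\tfrac\kappa4,\qquad\alpha\beta=2,\qquad\alpha\theta=\beta,\qquad\eta=\tfrac{\kappa}{512},\qquad2\alpha\Lambda=\tfrac1{64\delta}.
\]
Fix an integer $q$ with $(1-\theta/2)^q\le\eta\delta/8$, and let
\[
c=\frac{\eta\delta}{16},\quad h=\ln\frac2c,\quad C=\Big(\frac\alpha\beta\Big)^{q+1},\quad\lambda=\frac{\theta}{8C},\quad Y=\Big\lceil\max\Big\{2h,\frac6\lambda\Big\}\Big\rceil,\quad r=\frac{Y}{\eta\delta}.
\]
Thus $r$ is an integer and $r\ge16\Lambda$. Finally, let $D=2\lceil\log_2n\rceil$.

\section{The One-Sided Search algorithm}\label{sec:alg}

The algorithm is shown in Figure~\ref{fig:alg}; the notation is defined below. A \emph{run} is a depth-first traversal of the complete $r$-ary tree of depth $D$. The work done by a node for one of its children is called a \emph{round}, and we identify the round with that child. Every node $u$ of depth $d\ge1$ receives a \emph{probe} $p^u\in\{-dU,\ldots,U\}^n$. Coordinate $i$ is \emph{at the floor} if $p^u_i=-dU$. For a node $v$ of depth $d$, let $v_0,v_1,\ldots,v_d=v$ be the path from the root to $v$.

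\begin{figure}[htb]
\begin{center}
\fbox{\parbox{0.92\textwidth}{
\begin{tabbing}
xx\=xxx\=xxx\=\kill
\textbf{Algorithm} \textsc{One-Sided Search}\\
\> $w\leftarrow1$ on each of the $N_0=2(n(U+1))^{q+1}$ accounts of the root;\\
\> \textbf{repeat} $\lceil\log_2N_0\rceil+1$ times: $w\leftarrow w\cdot\textsc{Visit}(\text{root},w)$.\\[6pt]
\textbf{Subroutine} \textsc{Visit}$(v,w)$\\
\> \textbf{if} $v$ is a leaf \textbf{then}\\
\>\> $y_i\leftarrow$ the $(D/2)$-th largest of $p^{v_1}_i,\ldots,p^{v_D}_i$, for all $i\in[n]$;\\
\>\> query $y$, record the answer, and \textbf{return} the constant function $1$;\\
\> $M\leftarrow1$;\\
\> \textbf{for} each child $u$ of $v$, in order, \textbf{do}\\
\>\> $\bar w\leftarrow w\cdot M$; compute the stakes $s^u$ by \eqref{eq:stake};\\
\>\> choose $p^u$ minimizing \eqref{eq:market};\\
\>\> $M_u\leftarrow\textsc{Visit}(u,w^u)$, with $w^u$ as in \eqref{eq:lend};\\
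\>\> compute $A_u$, and then $B_u$ and $F_u$ by \eqref{eq:bet} and \eqref{eq:update};\\
\>\> $M\leftarrow M\cdot F_u$;\\
\> \textbf{return} $M$.
\end{tabbing}}}
\caption{The search algorithm. Weights and multipliers are functions on accounts, and are multiplied pointwise.}\label{fig:alg}
\end{center}
\end{figure}

\subsection{Stakes and credible coordinates}

Let $\nu_u(i)$ be the fraction of the leaves below $u$ whose answer is $i$. The \emph{stakes} of round $u$ are
\begin{equation}\label{eq:stake}
s^u_i=\frac1r\sum_{u'\text{ an earlier sibling of }u}\nu_{u'}(i).
\end{equation}
Their sum is at most $1$.

For a set $X$ of leaves, define the \emph{content} of $X$ at a node recursively. If $v$ is a leaf, then $\cont_v(X)=[v\in X]$. Otherwise,
\[
\cont_v(X)=\min\Big\{1,\ \frac\Lambda r\sum_{u\text{ child of }v}\cont_u(X)\Big\}.
\]
Content is monotone in $X$. Let $X_{u,i}$ be the set of leaves below $u$ whose answer is $i$ and whose query has $y_i\le p^u_i$. The \emph{credible} coordinates of round $u$ are
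\[
A_u=\{i:\ \cont_u(X_{u,i})\ge\kappa\}.
\]
The round is \emph{productive} if $s^u(A_u)\ge\kappa$. It is \emph{winning} if it is productive and no coordinate of $A_u$ is at the floor.

\subsection{Accounts and probes}

A \emph{tuple} is a sequence $e=((i_0,a_0),\ldots,(i_q,a_q))$ with $i_k\in[n]$ and $a_k\in\{0,\ldots,U\}$; repetitions are allowed. It represents the guess that $z_{i_k}=a_k$ for all $k$. The entry with index $0$ is the \emph{pivot}, and the others are the \emph{members}.

The \emph{accounts} of a node $v$ of depth $d$ are the pairs $(e,\ell)$, where $e$ is a tuple and $\ell\in\{\ast,0,1,\ldots,d\}$. Those with $\ell=\ast$ are \emph{idle}, and the others are \emph{active}. An active account $g=(e,\ell)$ has the \emph{threshold}
\[
t(g)=0\quad\text{if }\ell=0,\qquad t(g)=(a_0-p^{v_\ell}_{i_0})^+\quad\text{if }\ell\ge1.
\]
Thus $0\le t(g)\le(d+1)U$. For $p\in\Z^n$, let
\[
\psi_g(p)=\max\big\{t(g),\ a_1-p_{i_1},\ \ldots,\ a_q-p_{i_q}\big\}.
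\]
Consider a round $u$ of $v$. Let $\bar w$ be the current weights, and let $W$ be the total weight of the active accounts. The probe $p^u$ is a minimizer of
\begin{equation}\label{eq:market}
\sum_{g\text{ active}}\bar w_g\,\psi_g(p)+\delta W\sum_{i\in[n]}s^u_ip_i\qquad\text{over }p\in\{-(d+1)U,\ldots,U\}^n.
\end{equation}
The child is called with the weights
\begin{equation}\label{eq:lend}
w^u(e,\ell)=\bar w(e,\ell)\quad\text{for }\ell\in\{\ast,0,\ldots,d\},\qquad w^u(e,d+1)=\bar w(e,\ast).
\end{equation}

\subsection{Updating the weights}

An active account $g$ is \emph{exposed} if $\psi_g(p^u)>t(g)$. It is \emph{hit} if some member has $i_k\in A_u$ and $a_k-p^u_{i_k}=\psi_g(p^u)$. Let $\ex_g$ and $\hit_g$ be the indicators of these events, and let
\begin{equation}\label{eq:bet}
B_u(g)=1+\eta(\ex_g-\delta)+\tfrac12\,[u\text{ is winning}]\,(\delta\kappa-\hit_g).
\end{equation}
Note that $1/4\le B_u\le2$. With $M_u$ denoting the function returned by the child, the multiplier of the round is
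\begin{equation}\label{eq:update}
\begin{aligned}
F_u(e,\ell)&=(1-c)B_u(e,\ell)+cM_u(e,\ell)\qquad(0\le\ell\le d),\\
F_u(e,\ast)&=1-2c+cM_u(e,\ast)+cM_u(e,d+1).
\end{aligned}
\end{equation}
All multipliers are positive. We write $M_v$ for the function returned by $v$.

\section{Analysis of the algorithm}\label{sec:analysis}

\begin{lemma}\label{lem:conserve}
Every call \textsc{Visit}$(v,w)$ satisfies $\sum_gw_gM_v(g)\le\sum_gw_g$.
\end{lemma}
\begin{proof}
This is trivial at a leaf. Consider a round $u$ of $v$, and let $p=p^u$.

Let us raise every coordinate with $p_i<U$ by one. In an exposed account, each maximizing member has $a_k-p_{i_k}>0$, and thus $p_{i_k}<U$. Hence $\psi_g$ drops by one. For the other accounts, $\psi_g$ is unchanged. Since $p$ minimizes \eqref{eq:market}, we get $\sum_g\bar w_g\ex_g\le\delta W$.

If the round is winning, then $p-1_{A_u}$ is also feasible in \eqref{eq:market}. As $\psi_g(p-1_{A_u})-\psi_g(p)=\hit_g$, we get $\sum_g\bar w_g\hit_g\ge\delta Ws^u(A_u)\ge\delta\kappa W$.

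Together, these give $\sum_{g\text{ active}}\bar w_gB_u(g)\le W$. Let $W_\ast$ be the idle weight. By induction on the height, $\sum w^uM_u\le W+2W_\ast$. Therefore
\[
\sum_g\bar w_gF_u(g)\le(1-c)W+(1-2c)W_\ast+c(W+2W_\ast)=W+W_\ast.\qedhere
\]
\end{proof}

\subsection{Productive rounds are frequent}

The next lemma holds for arbitrary answers and arbitrary probes. It is the part of the analysis that replaces a dual solution.

\begin{lemma}\label{lem:productive}
In every run there is a depth $d\in[D]$ such that at least one quarter of the nodes of depth $d$ are productive.
\end{lemma}
\begin{proof}
Pick a leaf uniformly at random. Let $v_0,\ldots,v_D$ be its path, $y$ its query and $i$ its answer. For this leaf, call level $d\in[D]$
\begin{itemize}
\item \emph{low}, if $y_i\le p^{v_d}_i$;
\item \emph{regular}, if $\nu_{v_j}(i)\le\Lambda^{j-d+1}\nu_{v_{d-1}}(i)$ for all $j$ with $d\le j\le D$;
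\item \emph{staked}, if $s^{v_d}_i\ge\nu_{v_{d-1}}(i)/16$.
\end{itemize}
By the choice of $y$, at least $D/2$ levels are low. We bound four kinds of exceptions.

\smallskip
\noindent\emph{(a) The expected number of irregular levels is at most $D/16$.}
Let $\xi_d=\ln(\nu_{v_d}(i)/\nu_{v_{d-1}}(i))$. The sum of the $\xi_d$ is $-\ln\nu_{v_0}(i)$. Its expectation is the entropy of $\nu_{v_0}$, which is at most $\ln n$. Given $v_{d-1}=v$ and $i$, a child $u$ is chosen with probability $x_u/r$, where $x_u=\nu_u(i)/\nu_v(i)$. Since $-x\ln x\le1/\mathrm e$, we have $\E(-\xi_d)^+\le1/\mathrm e$. Thus
\[
\E\sum_d\xi_d^+\le\ln n+D/\mathrm e\le D.
\]
Take the first irregular level $d$. There is a $j\ge d$ with $\xi_d+\dots+\xi_j>(j-d+1)\ln\Lambda$. Remove the block $d,\ldots,j$ and continue after $j$. These disjoint blocks cover all irregular levels. Hence there are at most $\sum_d\xi_d^+/\ln\Lambda$ such levels, and $\ln\Lambda>16$.

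\smallskip
\noindent\emph{(b) Level $d$ is regular but not staked with probability at most $1/8$.}
Condition on $v_{d-1}=v$ and on $i$. The children $u$ with $s^u_i<\nu_v(i)/16$ form an initial segment. Let $u$ be the last of them. The earlier ones have total probability $s^u_i/\nu_v(i)<1/16$. If $v_d=u$ and the level is regular, then $\nu_u(i)\le\Lambda\nu_v(i)$. This case has probability at most $\Lambda/r\le1/16$.

\smallskip
\noindent\emph{(c) Level $d$ is low and regular, but $i\notin A_{v_d}$, with probability at most $\Lambda\kappa$.}
Fix $v_d=u$ with parent $v$, and a coordinate $i$. Let $X\subseteq X_{u,i}$ consist of the leaves for which level $d$ is regular. For a node $u'$ of depth $j$ in the subtree of $u$, let $m(u')$ be the fraction of its leaves that lie in $X$. We claim that
\[
m(u')\le\Lambda^{j-d+1}\,\nu_v(i)\,\cont_{u'}(X).
\]
This is clear if $m(u')=0$. If $m(u')>0$ and $\cont_{u'}(X)=1$, then it follows from $m(u')\le\nu_{u'}(i)$ and regularity. In the remaining case, $u'$ is not a leaf, and its content is $\Lambda$ times the average content of its children. The claim then follows by averaging the claims for the children.

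For $i\notin A_u$ we obtain $m(u)\le\Lambda\kappa\,\nu_v(i)$. Summing over $i$ proves (c).

\smallskip
\noindent\emph{(d) Level $d$ is regular and staked and $i\in A_{v_d}$, but $v_d$ is not productive, with probability at most $16\Lambda\kappa$.}
Given $v_d=u$, each contributing coordinate has $\nu_u(i)\le\Lambda\nu_{v_{d-1}}(i)\le16\Lambda s^u_i$. Moreover, $s^u(A_u)<\kappa$.

\smallskip
If a low level is not an exception of these four kinds, then its node is productive. Hence the average over $d$ of the probability that $v_d$ is productive is at least $\frac12-\frac1{16}-\frac18-\frac{17}{512}>\frac14$.
\end{proof}

\subsection{States and their gains}

For the rest of this section, assume that $z\in\{0,\ldots,U\}^n$ is consistent with all answers. The notions introduced here are used only in the analysis.

A leaf with query $y$ is \emph{$t$-unsafe} if $\max_j(z_j-y_j)>t$. Let $\varphi_v(t)$ be the content at $v$ of the set of $t$-unsafe leaves. It is nonincreasing in $t$.

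\begin{lemma}\label{lem:credible}
If $\varphi_u(t)<\kappa$, then no coordinate $i$ with $z_i-p^u_i\ge t$ belongs to $A_u$.
\end{lemma}
\begin{proof}
By \eqref{eq:consistent}, every leaf in $X_{u,i}$ has $\max_j(z_j-y_j)>z_i-y_i\ge z_i-p^u_i\ge t$. Thus $\cont_u(X_{u,i})\le\varphi_u(t)<\kappa$.
\end{proof}

A \emph{state} at a node $v$ of depth $d$ is a triple $S=(\omega,\ell,j)$ with $\omega\in\R^n_{>0}$, $\ell\in\{0,\ldots,d\}$ and $j\in[n]$. Its threshold $t$ is the common threshold of the accounts with label $\ell$ and pivot $(j,z_j)$. We require that, for all $i\in[n]$,
\begin{equation}\label{eq:state}
\omega_i\ge\frac1n\,\alpha^{k_i}\beta^{d-k_i},\qquad\text{where }k_i=\big|\{l\in[d]:\ z_i-p_i^{v_l}>t\}\big|.
\end{equation}
Let $Z=\sum_i\omega_i$, and let $\pi=\omega/Z$. Draw $i_0,\ldots,i_q$ independently from $\pi$, and let $e$ be the tuple with entries $(i_k,z_{i_k})$. Let $e^j$ arise from $e$ by replacing the pivot with $(j,z_j)$. Define
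\begin{align*}
G_v(S)&=\E\ln M_v(e^j,\ell)+\E\ln M_v(e,\ast),\\
H_v(S)&=\E(\ln M_v(e^j,\ell)-h)^++\E(\ln M_v(e,\ast)-h)^+.
\end{align*}
Clearly, $H_v(S)\ge(G_v(S)-2h)^+$. If $v$ is not a leaf, then $G_v(S)=\sum_u\Delta_u$, summed over the children of $v$, where
\[
\Delta_u=\E\ln F_u(e^j,\ell)+\E\ln F_u(e,\ast).
\]

Let us fix $S$ and a child $u$, and write $\sigma_i=z_i-p^u_i$. The round is \emph{heavy} if $\pi\{i:\sigma_i>t\}>\theta$, and \emph{light} otherwise. We pass from $S$ to states at $u$ in two ways.

\smallskip
\noindent\emph{Keeping the threshold.} Multiply $\omega_i$ by $\alpha$ if $\sigma_i>t$, and by $\beta$ otherwise. Keep $\ell$ and $j$. The new total is at most $\alpha Z$. In a light round, it is at most $(\alpha\theta+\beta)Z=2\beta Z$. Let $H_u^{\rm keep}$ be the value of $H_u$ at this state.

\smallskip
\noindent\emph{Raising the threshold.} This is done only in heavy rounds. Let $\tau$ and $\tau'$ be the smallest integers with $\pi\{\sigma_i>\tau\}\le\theta$ and $\pi\{\sigma_i>\tau'\}\le\theta/2$, respectively. Let $J=\{i:\tau\le\sigma_i\le\tau'\}$. Then
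\begin{equation}\label{eq:quantile}
t<\tau\le\tau',\qquad\pi\{\sigma_i\ge\tau'\}>\theta/2,\qquad\pi(J)>\theta/2.
\end{equation}
For $j'\in J$, multiply $\omega_i$ by $\alpha$ if $\sigma_i>\sigma_{j'}$, and by $\beta$ otherwise. Use the label $d+1$ and the pivot $j'$. The new threshold is $\sigma_{j'}$. Condition \eqref{eq:state} is preserved, since a larger threshold can only decrease the earlier counts. The new total is at most $2\beta Z$. Let $H_u^{\rm raise}$ be the average of $H_u$ over these states, with $j'$ drawn from $\pi$ conditioned on $J$. In light rounds, set $H_u^{\rm raise}=0$.

\begin{lemma}\label{lem:transfer}
$\Delta_u\ge\E\ln B_u(e^j,\ell)-6c+\lambda\,(H_u^{\rm keep}+H_u^{\rm raise})$.
\end{lemma}
\begin{proof}
Let $T_1,T_2,T_3$ be the expectations of $(\ln M_u(g)-h)^+$ for $g=(e^j,\ell)$, $g=(e,\ast)$ and $g=(e,d+1)$, respectively, with $e$ drawn using $\pi$. Let $T=T_1+(T_2+T_3)/2$. From \eqref{eq:update} and $B_u\le2$ we obtain
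\begin{align*}
F_u(e^j,\ell)&\ge(1-c)\,B_u(e^j,\ell)\,\max\{1,\ \tfrac c2M_u(e^j,\ell)\},\\
F_u(e,\ast)&\ge(1-2c)\,\max\{1,\ \tfrac c2M_u(e,\ast),\ \tfrac c2M_u(e,d+1)\}.
\end{align*}
Taking logarithms gives $\Delta_u\ge\E\ln B_u(e^j,\ell)-6c+T$.

Each new state has total at least $\beta Z$. Hence its distribution is at most $(\alpha/\beta)\pi$ in every coordinate. It follows that $H_u^{\rm keep}\le C(T_1+T_2)$. In a raised state, the pivot is also drawn from $\pi$, conditioned on $J$. Thus $H_u^{\rm raise}\le C(T_3/\pi(J)+T_2)$. By \eqref{eq:quantile}, the sum of the two is at most $6CT/\theta\le T/\lambda$.
\end{proof}

The next lemma says that unsafe leaves make the correct accounts grow. The factor $1/Z$ in part (i) is what prevents errors from accumulating over the $D$ levels.

\begin{lemma}\label{lem:main}
Let $S$ be a state at $v$, with threshold $t$ and total $Z$.
\begin{enumerate}[(i)]
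\item If $x:=\varphi_v(t)/Z\ge2$, then $G_v(S)\ge Yx$.
\item If $Z\le1$, then every child $u$ of $v$ satisfies
\[
\Delta_u\ge-3\eta\delta+\frac\eta8\,[u\text{ is heavy}]+\frac{\delta\kappa}8\,[u\text{ is productive}]+\frac\lambda2\,(H_u^{\rm keep}+H_u^{\rm raise}).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
We use induction on the height of $v$. Let $v$ be a $t$-unsafe leaf. Then $z_i-y_i>t$ for some $i$. More than $D/2$ of the probes have $p_i\le y_i$, and thus $k_i>D/2$. By \eqref{eq:state}, $Z\ge(\alpha\beta)^{D/2}/n\ge1$. Hence $x\le1$ at every leaf, and there is nothing to prove.

Let $v$ be an inner node. Part (i) for a child $u$, together with $Y\ge2h$, shows the following for every state $S'$ at $u$ with ratio $x'$:
\begin{equation}\label{eq:child}
x'\ge2\quad\Longrightarrow\quad H_u(S')\ge Yx'-2h\ge Yx'/2.
\end{equation}

\emph{Proof of (ii).} Call the round \emph{broken} if it is light and $\varphi_u(t)\ge\kappa$, or if it is heavy and $\varphi_u(\tau')\ge\kappa$. Write $B=B_u(e^j,\ell)$. We apply Lemma~\ref{lem:transfer} in three cases; note that $6c=3\eta\delta/8$.

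\smallskip
\noindent\textbf{Case I: the round is broken.} Consider the kept state if the round is light, and any raised state if it is heavy. Its total is at most $2\beta=\kappa/2$. Its threshold is $t$ in the first case and at most $\tau'$ in the second. Hence its ratio is at least $2$, and \eqref{eq:child} gives $H_u^{\rm keep}+H_u^{\rm raise}\ge Y$. Half of the last term in Lemma~\ref{lem:transfer} is thus at least $\lambda Y/2\ge3$. Since $\ln B\ge-2$, the claim follows.

\smallskip
\noindent\textbf{Case II: the round is light and not broken.} By Lemma~\ref{lem:credible}, $A_u$ contains no coordinate with $\sigma_i\ge t$. Hence the account $(e^j,\ell)$ is never hit, and $\ln B\ge\ln(1-\eta\delta)\ge-2\eta\delta$. A coordinate at the floor has $\sigma_i\ge(d+1)U\ge t$, so it is not in $A_u$. Consequently, if the round is productive, then it is winning. In that case, $B\ge1+\delta\kappa/2-\eta\delta\ge1+\delta\kappa/4$, and $\ln B\ge\delta\kappa/8$.

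\smallskip
\noindent\textbf{Case III: the round is heavy and not broken.} By \eqref{eq:quantile}, some member has $\sigma_i\ge\tau'>t$ with probability at least $1-(1-\theta/2)^q\ge1-\eta\delta/8$. The account is then exposed. It is not hit, by Lemma~\ref{lem:credible} applied to $\tau'$. Thus $B\ge1+\eta/2$ and $\ln B\ge\eta/4$. In the remaining event, $\ln B\ge-2$. Hence $\E\ln B\ge\eta/4-3\eta\delta/8$, which suffices because $\delta\kappa\le\eta$.

\smallskip
\emph{Proof of (i).} If $x\ge2$, then $Z\le1/2$, so (ii) applies. For a child $u$, let $Z_u$ be the total of the kept state. By \eqref{eq:child}, $\varphi_u(t)/Z_u\le2+2H_u^{\rm keep}/Y$. Further, $Z_u/Z\le\alpha$, and $Z_u/Z\le2\beta$ in light rounds. Let
\[
Q=\sum_u\big([u\text{ is heavy}]+H_u^{\rm keep}/Y\big).
\]
The definition of content gives
\[
x\le\frac\Lambda r\sum_u\frac{\varphi_u(t)}Z\le4\beta\Lambda+\frac{2\alpha\Lambda}r\,Q\le1+\frac Q{64\delta r}.
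\]
As $x\ge2$, we get $Q\ge32\delta rx$. Let us sum (ii) over the children, using $\lambda Y/2\ge\eta/8$. We obtain
\[
G_v(S)\ge-3\eta\delta r+\frac\eta8\,Q\ge\eta\delta r\,(4x-3)\ge Yx.\qedhere
\]
\end{proof}

\subsection{Bounding the number of runs}

Let $S_0$ be the state at the root with $\omega_i=1/n$ for all $i$, $\ell=0$ and $j=1$. Its total is $1$.

\begin{lemma}\label{lem:root}
In every run, $G_{\rm root}(S_0)\ge2$.
\end{lemma}
\begin{proof}
Follow a uniformly random path $v_0,\ldots,v_D$. Obtain a state $S_k$ at $v_k$ from $S_{k-1}$ as follows. If the round is light, keep the threshold. If it is heavy, raise it, with a random pivot from $J$ as above. All these states have total at most $1$. Let $g_k=\E\,G_{v_k}(S_k)$. By Lemma~\ref{lem:main}(ii),
\[
g_{k-1}\ge r\Big(-3\eta\delta+\frac{\delta\kappa}8\Pr(v_k\text{ is productive})+\frac\lambda2\,(g_k-2h)^+\Big).
\]
Let $d$ be the depth given by Lemma~\ref{lem:productive}. Since $\delta\kappa/32=16\eta\delta$, we have $g_{d-1}\ge13\eta\delta r\ge2Y$. Whenever $g_k\ge2Y$, we have $g_k-2h\ge Y$, and so $g_{k-1}\ge r(3-3\eta\delta)\ge2Y$. Hence $g_0\ge2Y\ge2$.
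\end{proof}

Every account of the root starts with weight $1$. By Lemma~\ref{lem:conserve}, its weight never exceeds $N_0$. Therefore the sum of $G_{\rm root}(S_0)$ over all runs is at most $2\ln N_0$. The algorithm makes more than $\ln N_0$ runs, in contradiction with Lemma~\ref{lem:root}. We conclude that no consistent $z$ exists.

\section{Bounding the running time and the encoding size}\label{sec:time}

The total number of nodes visited is $T=O(r^D\log(nU))=n^{O(1)}\log U$. The number of accounts is polynomial in $U$ rather than in $\log U$, so the weights have to be stored implicitly.

Fix the coordinates $i_0,\ldots,i_q$ of a tuple; there are $n^{q+1}$ choices. For each label, we regard the weights and multipliers as functions of $a\in\{0,\ldots,U\}^{q+1}$. Whether an account is exposed or hit is decided by the order of the numbers $0$, $a_0-p^{v_\ell}_{i_0}$ and $a_k-p^u_{i_k}$. Thus each round contributes $O(D)$ hyperplanes of the form $a_k=\text{const}$ or $a_k-a_{k'}=\text{const}$. The constants are integers of absolute value $O(DU)$.

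All weights and multipliers are constant on the relatively open cells of the arrangement of the hyperplanes generated so far. The dimension $q+1$ is fixed. Hence the arrangement has polynomially many cells, and it can be maintained in polynomial time. We store one value for each cell and label.

The coefficients in \eqref{eq:bet} and \eqref{eq:update} are fixed dyadic rationals. By induction, the values of $M_v$ are dyadic rationals whose size is linear in the number of nodes below $v$. All weights therefore have $O(T)$ bits. The frequencies, stakes and contents have $O(D)$ bits, and are computed directly from the recorded answers.

It remains to minimize \eqref{eq:market}. To evaluate it at an integer point $p$, refine the arrangement so that $\psi_g(p)$ is a linear function of $a$ on each cell. The sum of this nonnegative integer function over a cell is the number of integer points in a polytope of dimension at most $q+2$. In fixed dimension, Barvinok's algorithm \cite{Bar} counts these in polynomial time. The total $W$ is computed in the same way.

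Next, let $p,p'\in\Z^n$ and $\bar p=(p+p')/2$. Then $\psi_g(\lceil\bar p\rceil)=\lfloor\psi_g(\bar p)\rfloor$ and $\psi_g(\lfloor\bar p\rfloor)=\lceil\psi_g(\bar p)\rceil$. As $2\psi_g(\bar p)$ is an integer, convexity gives
\[
\psi_g(\lceil\bar p\rceil)+\psi_g(\lfloor\bar p\rfloor)=2\psi_g(\bar p)\le\psi_g(p)+\psi_g(p').
\]
Hence the objective in \eqref{eq:market} is discretely midpoint convex, or equivalently, $L^\natural$-convex. Such a function can be minimized over a box, given an evaluation oracle, in time polynomial in $n$ and the logarithm of the side length \cite[Section~10.3]{Mur}. This completes the proof of Theorem~\ref{thm:search}.

\section{Problem transformations}\label{sec:transform}

\subsection{From convex feasibility to one-sided search}

We use the ellipsoid method in the following standard form \cite[Section~3.2]{GLS}. Assume that each point of $[-1,1]^N$ it proposes is answered with a rational halfspace that excludes the point, of encoding size polynomial in $N$ and $\log(1/\zeta)$. Then, after polynomially many steps, the intersection of the cube with these halfspaces has volume less than $\zeta^N$.

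\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $N=n+1$, and index the coordinates by $0,\ldots,n$. Let $\eps'=\eps/3$, and let $\zeta$ be the largest power of two not exceeding $\eps'/(32N^2)$.

Suppose that an admissible box exists, with center $c$ and radii $\rho_i$. Put $c_0=\mu_0=1$ and $\mu_i=\rho_i/\eps$ for $i\in[n]$, so that $|c_i|\le\mu_i$. If a cut $a$ is valid on the box, then $\eps\sum_{i\ge1}|a_i|\mu_i\le-a^\top c$. We also have $|a_0|\le-a^\top c+\sum_{i\ge1}|a_i|\mu_i$. Writing $|a|$ for the vector of absolute values, we obtain
\begin{equation}\label{eq:robust}
a^\top c+\eps'\,|a|^\top\mu\le0.
\end{equation}
This also holds for $a=(-1,0,\ldots,0)$.

We run \textsc{One-Sided Search} in dimension $N$ with $U=2R+\lceil\log_2(1/\eps)\rceil$. Unless a feasible point is found, we answer every query consistently with the vector $z_i=\lfloor\log_2\mu_i\rfloor+R$. As $z\in\{0,\ldots,U\}^N$, Theorem~\ref{thm:search} then shows that a feasible point must be found.

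Consider a query $y$. Let $\hat c_i=2^{-y_i}c_i/\gamma$ and $\hat\mu_i=2^{-y_i}\mu_i/\gamma$, where $\gamma=\max_j2^{-y_j}\mu_j$. If $i$ maximizes $z_i-y_i$, then $\hat\mu_i>1/2$. It thus suffices to identify a coordinate with $\hat\mu_i\le1/2$.

Let $\Pi$ be the orthogonal projection onto the subspace
\[
\big\{v\in\R^N:\ A\,(2^{y_1}v_1,\ldots,2^{y_n}v_n)^\top=2^{y_0}v_0\,b\big\}.
\]
This subspace contains $\hat c$. We run the ellipsoid method in $[-1,1]^N$. When it proposes $\xi$, let $v=\Pi\xi$. If $v_0\le0$, let $a=(-1,0,\ldots,0)$. Otherwise, submit the point $x_i=2^{y_i-y_0}v_i/v_0$ to the oracle. It satisfies $Ax=b$, so we are done if it is accepted. If it is not, let $a$ be the cut returned.

Let $\hat a$ be the vector $(2^{y_i}a_i)_i$, normalized to $\|\hat a\|_1=1$. In both cases, $(\Pi\hat a)^\top\xi=\hat a^\top v\ge0$. By rounding to $O(\log(N/\eps))$ bits, compute rational vectors $a'$ and $a''$ with
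\[
\|a'-\Pi\hat a\|_1\le\zeta,\qquad0\le a''\le|\hat a|,\qquad\|a''\|_1\ge1/2.
\]
Since $a'^\top\xi\ge-\zeta$, the halfspace $\{\xi':a'^\top\xi'\le-2\zeta\}$ excludes $\xi$. We return this halfspace. (If $a'=0$, it is empty, and the ellipsoid method stops.)

At the end, the intersection $Q$ of these halfspaces with the cube has volume less than $\zeta^N$. Consider the rational polytope
\[
P=\big\{(\xi,s):\ |\xi_i|\le s_i\le1\ \ \forall i,\quad a'^\top\xi+\eps'\,a''^\top s\le\zeta\ \text{ for all pairs }(a',a'')\text{ generated}\big\}.
\]
By \eqref{eq:robust} and $\Pi\hat c=\hat c$, we have $(\hat c,\hat\mu)\in P$.

We claim that some coordinate $i$ has $s_i\le1/2$ throughout $P$. If not, then averaging $N$ points of $P$ gives $(\bar\xi,\bar s)\in P$ with $\bar s_i>1/(2N)$ for all $i$. Hence $a'^\top\bar\xi\le\zeta-\eps'/(4N)$ for every pair. Since $\|a'\|_1\le N+1$, every $\xi$ with $\|\xi-\bar\xi/2\|_\infty\le\zeta$ satisfies
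\[
a'^\top\xi\le\frac\zeta2-\frac{\eps'}{8N}+(N+1)\zeta\le-2\zeta.
\]
Thus $Q$ contains a cube of side $2\zeta$, a contradiction. We find such a coordinate by solving $N$ linear programs of polynomial size, and give it as the answer. This proves (i).

For (ii), we do not stop at an accepted point $\hat x$. Instead, we use the cut $g'^\top(x-\hat x)\le0$, where $g'$ is the subgradient at $\hat x$; if $g'=0$, then $\hat x$ is optimal. At the end, we output the best accepted point. If $g$ were smaller than this best value throughout some admissible box, then every cut would be valid on that box. The argument above uses nothing else, so all answers would be consistent with its vector $z$. This contradicts Theorem~\ref{thm:search}.

The powers $2^{y_i}$ are computed by repeated squaring, using $O(\log(DU))$ operations each. The projection is computed by Gaussian elimination, and the roundings by binary search. Only rounded vectors enter the ellipsoid method, which gives the stated bound on the size of the numbers. If there are no equations, then $\Pi$ is the identity. The submitted points are then floating point vectors of polynomial length, and only the leading bits of $\hat a$ are needed. This gives the statement on Turing machines.
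\end{proof}

\subsection{Concave generalized flows}

Let $(V,E)$ be a connected directed graph with $m$ arcs, a sink $t\in V$, node demands $b$, and capacities $2^{-R}\le u_e\le2^R$. Each arc has a concave nondecreasing gain function $\Gamma_e:[0,u_e]\to\R$ with $\Gamma_e(0)=0$. There is a convex nondecreasing cost function $\mathcal C$ on the flows, which need not be separable. It is assumed to be $2^R$-Lipschitz in the maximum norm. Oracles return values, and supergradients or subgradients, at positive arguments. For $\gamma\ge1$, define the excess
\[
e_i^\gamma(f)=\gamma\sum_{e\text{ entering }i}\Gamma_e(f_e)-\sum_{e\text{ leaving }i}f_e-b_i.
\]
The problem is to maximize $e^1_t(f)-\mathcal C(f)$ subject to $0\le f\le u$ and $e_i^1(f)\ge0$ for all $i\ne t$.

\begin{corollary}\label{cor:flow}
Assume the problem is feasible, and let $0<\eps\le1$. Using $\operatorname{poly}(m,\log(1/\eps),\log R)$ operations and oracle calls, we can find $0\le f\le u$ such that $e_i^{1+\eps}(f)\ge-2^{-R}$ for all $i\neq t$, and
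\[
e_t^{1+\eps}(f)-\mathcal C(f)\ge e^1_t(f^*)-\mathcal C(f^*)-2^{-R}\quad\text{for every feasible }f^*.
\]
\end{corollary}
\begin{proof}
Let $\sigma=2^{-2R-1}/m$. Apply Theorem~\ref{thm:main}(ii) to $g=\mathcal C-e_t^{1+\eps}$ and
\[
K=\{f:\ \sigma/2\le f_e\le u_e\ \ \forall e\in E,\quad e_i^{1+\eps}(f)\ge-2^{-R}\ \ \forall i\ne t\}.
\]
For a feasible $f^*$, let $\hat f_e=\max\{f^*_e,\sigma\}$, and consider $B=\prod_e[\hat f_e/(1+\eps),\hat f_e]$. This is an $(\eps/4,R')$-box for $R'=2R+\lceil\log_2(8m/\eps)\rceil$.

Let $f\in B$. Concavity and monotonicity give $(1+\eps)\Gamma_e(f_e)\ge\Gamma_e(f^*_e)$, and we have $f_e\le f_e^*+\sigma$. Hence $e_i^{1+\eps}(f)\ge e^1_i(f^*)-m\sigma$ for every node $i$, and $\mathcal C(f)\le\mathcal C(f^*)+2^R\sigma$. As $m\sigma+2^R\sigma\le2^{-R}$, we have $B\subseteq K$, and the objective bound holds throughout $B$.
\end{proof}

For comparison, V\'egh's algorithm for concave generalized flows without costs \cite{Veg2} leaves the gains unchanged, but its running time bound for additive error $2^{-R}$ grows linearly with $R$.

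\subsection{Tropical polyhedra with a separation oracle}

Consider a system of inequalities of the form $x_i\le\max_{j\in S}(c_j+x_j)$, with $S\subseteq[n]$. For explicitly listed systems, feasibility is equivalent to solving mean payoff games \cite{AGG}. Here, the system may have arbitrarily many inequalities.

\begin{corollary}
Assume such a system has a solution in $\{0,\ldots,U\}^n$. Assume also that an oracle returns some violated inequality for every infeasible point. Then an integer solution can be found in time $\operatorname{poly}(n,\log U)$.
\end{corollary}
\begin{proof}
If a query $y$ violates an inequality, answer with the index $i$ on its left hand side. For a solution $z$, there is a $j\in S$ with $z_i\le c_j+z_j$, whereas $y_i>c_j+y_j$. Thus $z_i-y_i<z_j-y_j$. By Theorem~\ref{thm:search}, some query must be feasible.
\end{proof}

\section{Conclusion}\label{sec:final}

For convex feasibility with a separation oracle, the orders of magnitude of a solution cost only as much as writing down their exponents. Three limitations should be noted.

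First, the degree of the polynomial is enormous, because of the constants $q$ and $r$. The result classifies the problem and does not give a practical method. It does not improve the known bounds for explicit linear programs \cite{LTF}. Is there a one-sided search algorithm of small degree?

Second, the algorithm is not strongly polynomial. For arbitrary oracles, the term $\log R$ is necessary. For polyhedra whose constraints are generated from a few real parameters, it may be possible to remove it by the compression techniques of \cite{FT,OAI}.

Third, Corollary~\ref{cor:flow} perturbs the gains. It therefore does not give the exact strongly polynomial algorithms for classes of concave generalized flows that were asked for in \cite{Veg}.

\begin{thebibliography}{99}
\small
\bibitem{AGG} M.~Akian, S.~Gaubert, and A.~Guterman. Tropical polyhedra are equivalent to mean payoff games. \emph{Internat. J. Algebra Comput.}, 22(1), 2012.
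\bibitem{Bar} A.~I. Barvinok. A polynomial time algorithm for counting integral points in polyhedra when the dimension is fixed. \emph{Math. Oper. Res.}, 19(4):769--779, 1994.
\bibitem{CLY} X.~Chen, Y.~Li, and M.~Yannakakis. Computing a fixed point of contraction maps in polynomial queries. In \emph{Proc. STOC}, 2024.
\bibitem{DKNOV} D.~Dadush, Z.~K. Koh, B.~Natura, N.~Olver, and L.~A. V\'egh. A strongly polynomial algorithm for linear programs with at most two nonzero entries per row or column. In \emph{Proc. STOC}, 2024.
\bibitem{MPG} Explicit strongly polynomial bounds for mean-payoff and parity games. arXiv:2612.09645, 2026.
\bibitem{Fea} J.~Fearnley. How OpenAI solved the $L_\infty$-norm contraction problem in polynomial time. arXiv:2612.02217, 2026.
\bibitem{FT} A.~Frank and \'E.~Tardos. An application of simultaneous Diophantine approximation in combinatorial optimization. \emph{Combinatorica}, 7(1):49--65, 1987.
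\bibitem{GLS} M.~Gr\"otschel, L.~Lov\'asz, and A.~Schrijver. \emph{Geometric Algorithms and Combinatorial Optimization}. Springer, 1988.
\bibitem{Kha} L.~G. Khachiyan. A polynomial algorithm in linear programming. \emph{Dokl. Akad. Nauk SSSR}, 244:1093--1096, 1979.
\bibitem{LTF} Y.~Li, J.~Tang, and C.~Fang. Strongly polynomial linear programming in $O(nm^2+m^{50})$ operations. arXiv:2612.15390, 2026.
\bibitem{LXF} T.~Lu, H.~Xiao, and Q.~Fang. A polynomial algorithm for stochastic mean-payoff games with a fixed number of random positions. arXiv:2611.35463, 2026.
\bibitem{Mur} K.~Murota. \emph{Discrete Convex Analysis}. SIAM, 2003.
\bibitem{OAI} OpenAI. Strongly polynomial linear programming. Preprint, 2026.
\bibitem{SF} A.~Soleymani and G.~Farina. A quasipolynomial algorithm for $\ell_\infty$ contractions. arXiv:2610.30122, 2026.
\bibitem{Tar} \'E.~Tardos. A strongly polynomial algorithm to solve combinatorial linear programs. \emph{Oper. Res.}, 34(2):250--256, 1986.
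\bibitem{Veg2} L.~A. V\'egh. Concave generalized flows with applications to market equilibria. \emph{Math. Oper. Res.}, 39(2):573--596, 2014.
\bibitem{Veg} L.~A. V\'egh. A strongly polynomial algorithm for generalized flow maximization. \emph{Math. Oper. Res.}, 42(1):179--211, 2017.
\end{thebibliography}

\end{document}
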